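\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{introMain}{Theorem \ref{thm main}}
\newtheorem*{introCayley}{Theorem \ref{thm cayley}}
\newtheorem*{introBall}{Corollary \ref{cor ball}}
\newtheorem*{introDegree}{Corollary \ref{cor degree}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\dbar}{\bar\partial}
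\newcommand{\wX}{\widetilde X}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\begin{document}

\title[Maximal $\SO(2n,q)$-Higgs bundles on K\"ahler manifolds]{Maximal $\SO(2n,q)$-Higgs bundles on K\"ahler manifolds and higher Teichm\"uller components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goldman proved that a surface group representation with maximal Euler number uniformizes the surface. We prove a theorem of this kind in every complex dimension. On a K\"ahler hyperbolic $n$-fold $X$, the Euler number of a flat $\SO_0(2n,q)$-bundle is at most $|\chi(X)|$. We show that equality holds if and only if $X$ is covered by a bounded symmetric domain and a finite index subgroup of $\pi_1(X)$ acts properly and cocompactly on a spacelike submanifold of pseudo-hyperbolic space. Thus all maximal representations are discrete and faithful, and a single characteristic number detects the higher Teichm\"uller components of Beyrer and Kassel. It also follows that ball quotients are the only negatively curved K\"ahler manifolds which have such components.
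\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first special components of representation varieties were found by maximizing a characteristic number. For a closed surface, Milnor \cite{Milnor} bounded the Euler number of a flat plane bundle, and Goldman \cite{Goldman} showed that the representations into $\SO_0(2,1)$ with extremal Euler number are the Fuchsian ones. Maximal representations into any Hermitian group, and in particular into $\SO_0(2,q)$, are again discrete and faithful \cite{BIW}. They form \emph{higher Teichm\"uller components}.

For $p>2$, Aparicio-Arroyo, Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira \cite{ABCGGO} discovered exotic components of surface group representations into $\SO(p,q)$ which no characteristic class detects; see \cite{BCGGO} for the general theory. The group $\SO_0(p,q)$ does have an Euler class, but it lies in degree $p$. This is also the dimension in which Beyrer and Kassel \cite{BK} found higher Teichm\"uller components for closed manifolds. Their components consist of \emph{spacelike cocompact} representations, those acting properly and cocompactly on a spacelike $p$-manifold in the pseudo-hyperbolic space $\HH^{p,q-1}$. The Euler number of such a representation is, up to sign, the Euler characteristic of the manifold.

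Two questions arise. Does the Euler number detect these components, as it does when $p=2$? And which manifolds have them? In this paper we answer both questions for K\"ahler hyperbolic manifolds. These are the compact K\"ahler manifolds with a K\"ahler form that has a bounded primitive on the universal cover \cite{Gromov}. They include all aspherical compact K\"ahler manifolds with hyperbolic fundamental group and all compact quotients of bounded symmetric domains. The class is closed under products and under passing to complex submanifolds.

\begin{introMain}
Let $X$ be a K\"ahler hyperbolic manifold of complex dimension $n\geq1$, let $q\geq2$, and let $\rho:\pi_1(X)\to\SO_0(2n,q)$ be any representation. Then
\[|e(\rho)|\leq|\chi(X)|.\]
Equality holds if and only if
\begin{enumerate}
\item the universal cover of $X$ is a bounded symmetric domain, and
\item the restriction of $\rho$ to a finite index subgroup is spacelike cocompact.
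\end{enumerate}
In particular, the representations for which equality holds form a union of connected components consisting entirely of discrete and faithful representations.
\end{introMain}

We call $\rho$ \emph{maximal} when equality holds. The theorem is a uniformization theorem with a purely topological hypothesis on the flat bundle. We do not assume that $X$ is aspherical, that $\rho$ is reductive, or that $\rho$ is related in any way to the complex structure. Every compact quotient of a bounded symmetric domain has a finite cover with a maximal representation, given by the adjoint representation. The case $n=1$ is known \cite{BIW,CTT}.

For hyperbolic groups, spacelike cocompact representations are the same as $\HH^{2n,q-1}$-convex cocompact representations, and they are Anosov \cite{DGK,BK}. We obtain the following classification.

\begin{introBall}
Let $X$ be an aspherical compact K\"ahler manifold of dimension $n\geq2$ with hyperbolic fundamental group. A representation $\pi_1(X)\to\SO_0(2n,q)$ is maximal if and only if it is $\HH^{2n,q-1}$-convex cocompact. If such a representation exists, then $X$ is a ball quotient, $q\geq n^2$, and on a finite index subgroup the representation can be deformed to $\Ad\oplus\alpha$. Here $\Ad$ is the adjoint representation on $\mathfrak{su}(n,1)$ and $\alpha$ takes values in $\mathrm O(q-n^2)$.
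\end{introBall}

For example, the negatively curved surfaces of Mostow and Siu \cite{MS} have no such representations for any $q$. Their real analogues, the Gromov--Thurston manifolds, do provide examples \cite{MST}. We also obtain a version of Kneser's theorem on maps between surfaces, with its equality case.

\begin{introDegree}
Let $X$ be a K\"ahler hyperbolic manifold and let $N$ be a closed oriented locally symmetric manifold of noncompact type of the same real dimension. Every continuous map $f:X\to N$ satisfies $|\deg f|\,|\chi(N)|\leq|\chi(X)|$. Equality holds if and only if $f$ is a homotopy equivalence followed by a finite covering, and then $X$ is locally symmetric.
\end{introDegree}

\begin{remark}
Neither (1) nor (2) extends to negatively curved manifolds which are not K\"ahler. The examples of \cite{MST} are not locally symmetric. The adjoint representation into $\SO_0(4,6)$ of a closed oriented real hyperbolic $4$-manifold has $|e|=\chi$, but it has no proximal elements and so is not convex cocompact. Our methods do not decide whether every representation of such a manifold with $|e|=\chi$ is discrete and faithful.
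\end{remark}

As in \cite{ABCGGO}, we study a component through a fixed point of the $\C^*$-action on Higgs bundles. On a curve, maximality forces a piece of the Higgs field to be an isomorphism for degree reasons, and this is the origin of the Cayley correspondence \cite{BGG}. In higher dimension the Euler number is a top Chern number, which slope stability does not control. Nevertheless we prove a pointwise statement of the same kind.

\begin{introCayley}
Let $(V,W,\theta)$ be a maximal fixed point. After passing to a finite cover, $V\cong T_X^*\oplus T_X$, and $\theta^2$ induces a nonzero parallel endomorphism of $\Sym^2T_i$ for each de Rham factor $T_i\subset T_X$ of the K\"ahler--Einstein metric.
\end{introCayley}

The proof has three steps. First, the Dolbeault complex of the spinor bundle of $V\oplus W$ splits into two halves, whose Euler characteristics are proportional to $|\chi(X)|\pm e(\rho)$. In the maximal case one half has no $L^2$-cohomology. Second, this vanishing survives a small positive twist, and a small twist is enough to isolate a point on a large cover. It follows that a certain Clifford multiplication is invertible at every point of $X$. Third, we cancel the Clifford factor in the Tannakian category of semistable sheaves. The tensor of Theorem \ref{thm cayley} then forces equality in the Miyaoka--Yau inequality along every factor with full holonomy, and it leads to the spacelike submanifold. The theorem of \cite{BK} carries the conclusion from the fixed point to its whole component.

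Several ingredients have a history. The use of twisted signatures to bound characteristic numbers of flat bundles goes back to Lusztig \cite{Lusztig} and Gromov \cite{Gromov96}; for the splitting of the Dolbeault complex on a curve see, for instance, \cite{KPW}. Eyssidieux \cite{Ey94,Ey99} extended the $L^2$-theory of \cite{Gromov} to variations of Hodge structure, deduced inequalities for the graded pieces of the Dolbeault complex, and studied their equality cases in terms of acyclicity. The inequality in Theorem \ref{thm main} follows quickly from his, applied to spinors. The main content of this paper is the case of equality. Earlier characterizations of locally symmetric varieties start from an equality of Chern numbers of $X$ \cite{Yau}, from a given Higgs bundle or family of abelian varieties \cite{Sim88,VZ}, or from a given holomorphic tensor \cite{CDS}. Maximality with respect to the degree two Toledo class, for ball quotients, was settled by Koziarz and Maubon \cite{KM} for classical groups. We borrow their use of the Chern--Weil formula along a foliation.

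\section{Higgs bundle background}

Throughout, $(X,\omega)$ is a connected K\"ahler hyperbolic manifold of dimension $n$, with fundamental group $\Gamma$, universal cover $\wX$ and holomorphic tangent bundle $T$. We have $(-1)^n\chi(X)>0$, the manifold $X$ is projective \cite{Gromov}, and $K_X$ is ample \cite{CY}.

\subsection{General definitions}
A representation $\rho:\Gamma\to\SO_0(2n,q)$ defines a flat bundle $E_\R$. It splits orthogonally as $V_\R\oplus W_\R$, where $V_\R$ is oriented and positive definite of rank $2n$, and $W_\R$ is negative definite. The \emph{Euler number} $e(\rho)=\int_Xe(V_\R)$ is locally constant in $\rho$. Both $e(\rho)$ and $\chi(X)$ are multiplicative in finite covers, so we may replace $X$ by a finite cover whenever convenient.

Let $E=V\oplus W$ be the complexification, with its bilinear form $\langle\,,\rangle$ and its conjugation. If $\rho$ is reductive, the splitting can be chosen to be harmonic \cite{Corlette,Sim92}. The flat connection is then
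\[D=\nabla+\theta+\theta^*.\]
The unitary connection $\nabla$ preserves $V$, $W$, the form and the conjugation, and it defines a holomorphic structure. The Higgs field $\theta$ is a holomorphic $1$-form. Its values $\theta(x)$, for $x\in T$, commute with each other, are skew for $\langle\,,\rangle$, and exchange $V$ and $W$. We have $\theta(x)^*=\overline{\theta(x)}$, and the curvature of $\nabla$ is $-[\theta,\theta^*]$. We call $(V,W,\theta)$ the \emph{Higgs bundle} of $\rho$. For subbundles and sections of $E$, the word \emph{parallel} refers to $\nabla$.

\subsection{The $\C^*$-action and its fixed points}
Every connected component of $\Hom(\Gamma,\SO_0(2n,q))$ contains a reductive representation such that $(V,W,\theta)\cong(V,W,\lambda\theta)$ for all $\lambda\in\C^*$. This is Simpson's theorem \cite[Theorem 3]{Sim92}. It holds for real forms because the action preserves the real structure, and the map from the real to the complex character variety is proper with finite fibers; see also \cite{KM}. We call such a Higgs bundle a \emph{fixed point}.

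\begin{lemma}\label{lem grading}
A fixed point has parallel decompositions $V=\bigoplus_{a\in\Z}V_a$ and $W=\bigoplus_{a\in\Z}W_a$, orthogonal for the harmonic metric, such that $\theta$ lowers the weight $a$ by one, $\overline{V_a}=V_{-a}\cong V_a^*$ and $\overline{W_a}=W_{-a}\cong W_a^*$.
\end{lemma}

\begin{proof}
For $|\lambda|=1$ the isomorphism can be chosen unitary, hence parallel, since harmonic metrics are unique up to automorphisms. These isomorphisms form a compact Lie group which surjects onto the circle. So there is a parallel self-adjoint $\psi\in\mathfrak{so}(V)\oplus\mathfrak{so}(W)$ with $[\psi,\theta]=-\theta$.

Let $\sigma$ be $-1$ on $V$ and $1$ on $W$. Then $u=\sigma e^{i\pi\psi}$ is orthogonal and commutes with $\theta$. Define $\psi'$ to be $t$ on the $e^{i\pi t}$-eigenbundle of $u$ for $-1<t<1$, and $0$ on its $(-1)$-eigenbundle. Then $\psi-\psi'$ has the same properties as $\psi$ and has integer eigenvalues. Take its eigenbundles.
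\end{proof}

\subsection{The K\"ahler--Einstein metric}\label{sec KE}
Since $K_X$ is ample, $X$ has a K\"ahler--Einstein metric of negative Ricci curvature. We use it to measure slopes, except where $\omega$ is specified. We recall some standard facts, for which see \cite{Besse,Kobayashi}.

After passing to a finite cover, the holonomy group is a connected group $K=K_1\times\dots\times K_s$, and $T=T_1\oplus\dots\oplus T_s$, with $K_i$ acting irreducibly on $T_i$. Let $n_i=\rk T_i$. By the Berger--Simons theorem, either the $i$-th de Rham factor of $\wX$ is a bounded symmetric domain, or $K_i=\U(n_i)$ with $n_i\geq2$. In both cases $K_i$ contains the unit scalars.

Let $\mu\neq0$ be the slope of $T$. An irreducible representation of $K$ on which the scalars act with weight $k$ defines a stable Hermite--Einstein bundle of slope $k\mu$. Holomorphic maps between Hermite--Einstein bundles of the same slope are parallel. In particular the $T_i$ are stable and pairwise non-isomorphic. Every endomorphism of $T$ is therefore a scalar on each $T_i$, and every direct summand of $T$ is a sum of some of the $T_i$.

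\subsection{Spacelike cocompact representations}
Let $\HH^{p,q-1}$ be the space of negative lines in $\R^{p,q}$. A representation into $\PO(p,q)$ is \emph{spacelike cocompact} if, through it, the group acts properly discontinuously and cocompactly on a connected complete spacelike $p$-dimensional submanifold of $\HH^{p,q-1}$. Such a representation has finite kernel and discrete image. A complete spacelike immersion of a connected $p$-manifold into the quadric $\langle v,v\rangle=-1$ is a graph, and it embeds in $\HH^{p,q-1}$ \cite{SST,BK}. The next theorem is proved in \cite[\S1]{BK}, using \cite{SST}.

\begin{theorem}[Beyrer--Kassel]\label{thm BK}
Let $p,q\geq2$, and let $\Lambda$ be the fundamental group of a closed aspherical $p$-manifold. Assume that $\Lambda$ has no infinite nilpotent normal subgroup. Then the spacelike cocompact representations form a union of connected components of $\Hom(\Lambda,\PO(p,q))$. If $\Lambda$ is hyperbolic, they are exactly the $\HH^{p,q-1}$-convex cocompact representations.
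\end{theorem}

\section{The spinor complex and the Milnor--Wood inequality}

\subsection{Summands of the Dolbeault complex}
Let $(S,\theta)$ be any harmonic bundle on $X$. Its Dolbeault complex is $(S\otimes\Omega^\bullet,\theta\wedge)$.

\begin{definition}
A \emph{summand} of the Dolbeault complex is a subcomplex with terms $C^j=S^{(j)}\otimes\Omega^j$, where the $S^{(j)}\subset S$ are parallel subbundles whose orthogonal complements also define a subcomplex. We write $\chi(C^\bullet)=\sum_j(-1)^j\chi(X,C^j)$.
\end{definition}

The next two results are proved in Appendix \ref{appendix}. The first is essentially due to Gromov and Eyssidieux.

\begin{proposition}\label{prop L2}
Every summand satisfies $(-1)^n\chi(C^\bullet)\geq0$. If $\chi(C^\bullet)=0$, then $\sum_j(-1)^j\rk C^j=0$ and $\sum_j(-1)^j\deg_\omega C^j=0$.
\end{proposition}

\begin{proposition}\label{prop exact}
Suppose that $\theta:T\to\End S$ is injective at some point. Let $C^\bullet$ be a summand with $\chi(C^\bullet)=0$ and $C^j=0$ for $j<n-1$. Then $C^{n-1}\to C^n$ is an isomorphism of vector bundles.
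\end{proposition}

\subsection{The inequality}\label{sec spinor}
Let $(V,W,\theta)$ be a fixed point with representation $\rho$. In this subsection and in the proof of Proposition \ref{prop clifford} we assume that $q$ is even. If it is not, we add to $W_0$ a trivial line on which $\theta$ vanishes.

The preimage of $\rho(\Gamma)$ in the spin group is finitely generated and linear, hence residually finite. So on a finite cover $\rho$ lifts to the spin group. Let $S$ be the harmonic bundle associated to the irreducible module of the Clifford algebra $\Cl(E)$. It has rank $2^{n+q/2}$. The volume element of $V$ gives a parallel splitting $S=S^+\oplus S^-$. Clifford multiplication by $V$ exchanges $S^+$ and $S^-$, and multiplication by $W$ preserves them. The Higgs field acts on $S$ through
\[\theta(x)\in V\otimes W\subset\Lambda^2E\subset\Cl(E),\]
so it exchanges $S^+$ and $S^-$. The grading of $E$ induces a grading $S^\pm=\bigoplus S^\pm_a$ by half-integers, which $\theta$ lowers by one. Hence the Dolbeault complex of $S$ is the direct sum of the summands $C_{m,\pm}^\bullet$ given by
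\begin{equation}\label{eq summands}
C^j_{m,\pm}=S^{\pm(-1)^{n-j}}_{m-j}\otimes\Omega^j.
\end{equation}

\begin{theorem}\label{thm MW}
Every representation $\rho:\Gamma\to\SO_0(2n,q)$ satisfies $|e(\rho)|\leq|\chi(X)|$. For a maximal fixed point, after possibly exchanging $S^+$ and $S^-$, we have $\chi(C^\bullet_{m,-})=0$ for all $m$.
\end{theorem}

\begin{proof}
We may assume that $\rho$ is a fixed point. Let $\chi_\pm=\sum_m\chi(C^\bullet_{m,\pm})$. By Riemann--Roch,
\begin{align*}
\chi_++\chi_-&=\int_X\ch(S)\sum_j(-1)^j\ch(\Omega^j)\td(X)=\rk(S)\,\chi(X),\\
\chi_+-\chi_-&=(-1)^n\int_X(\ch S^+-\ch S^-)\sum_j\ch(\Omega^j)\td(X).
\end{align*}
Let $\pm x_1,\dots,\pm x_n$ be the Chern roots of $V$. Then $\ch S^+-\ch S^-$ is $\pm\prod_k(e^{x_k/2}-e^{-x_k/2})$ times a class with constant term $2^{q/2}$. On $X$ this equals $\pm2^{q/2}e(V_\R)$. Since $\sum_j\rk\Omega^j=2^n$, we get $\chi_+-\chi_-=\pm\rk(S)\,e(\rho)$. Thus the two numbers $(-1)^n\chi_\pm$ are
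\[\tfrac12\rk(S)\big(|\chi(X)|+e(\rho)\big)\quad\text{and}\quad\tfrac12\rk(S)\big(|\chi(X)|-e(\rho)\big).\]
By Proposition \ref{prop L2}, each is a sum of non-negative terms. Both statements follow.
\end{proof}

\section{Classification of maximal fixed points}

In this section and the next, $(V,W,\theta)$ is a maximal fixed point.

\subsection{The Clifford isomorphism}
Write $F=V_{-1}$, so that $F^*=V_1$, and define
\[\Phi:T\otimes F^*\to W_0,\quad\Phi(x\otimes f)=\theta(x)f,\qquad Q(A,B)=\langle\Phi(A),\Phi(B)\rangle.\]
We have
\begin{equation}\label{eq Q}
Q(x\otimes f,y\otimes g)=-\langle f,\theta(x)\theta(y)g\rangle.
\end{equation}
This is symmetric in $x,y$, and therefore also in $f,g$. So we can regard $Q$ as a holomorphic map $\Sym^2T\to\Sym^2F$.

Let $M=\Cl(T\otimes F^*,Q)$ be the bundle of Clifford algebras of the possibly degenerate form $Q$. As a vector bundle it is $\Lambda^\bullet(T\otimes F^*)$. Using dual bases $e_k$ and $e^k$ of $F$ and $F^*$, define
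\[c:T\otimes M\to F\otimes M,\qquad c(x\otimes m)=\sum_ke_k\otimes(x\otimes e^k)\cdot m.\]

\begin{proposition}\label{prop clifford}
We have $V=V_1\oplus V_{-1}$, and $c$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $b$ be the highest weight of $S$. The subbundle $S_b$ is the annihilator of $E_{>0}$. It is a bundle of irreducible $\Cl(E_0)$-modules, and $S\cong\Lambda^\bullet(E_{<0})\otimes S_b$.

The summand $C^\bullet_{b+n,-}$ has the single term $S_b^-\otimes\Omega^n$. By Theorem \ref{thm MW} and Proposition \ref{prop L2}, $S_b^-=0$. A non-isotropic vector of $V_0$ would act invertibly on $S_b$ and exchange $S_b^+$ with $S_b^-$. Hence $V_0=0$.

Next, $S_{b-1}=E_{-1}\otimes S_b$, so $S^-_{b-1}=F\otimes S_b$. The summand $C^\bullet_{b+n-1,-}$ is
\[S_b\otimes\Omega^{n-1}\longrightarrow F\otimes S_b\otimes\Omega^n.\]
The Euler form of $(V_\R,\nabla)$ is a polynomial in $[\theta,\theta^*]$, so it vanishes wherever $\theta:T\to\End E$ has a kernel. As $e(\rho)\neq0$, Proposition \ref{prop exact} applies, and this map is an isomorphism.

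The components of $\theta(x)$ lie in the bundles $V_a\otimes W_{-1-a}$. Since $V_0=0$ and $E_{>0}$ annihilates $S_b$, only the component with $a=-1$ acts nontrivially on $S_b$. Using $\Omega^{n-1}=T\otimes\Omega^n$, we find that
\begin{equation}\label{eq clifford}
T\otimes S_b\to F\otimes S_b,\qquad x\otimes s\mapsto\sum_ke_k\otimes\Phi(x\otimes e^k)\cdot s
\end{equation}
is an isomorphism. Thus $\rk F=n$ and $V=V_1\oplus V_{-1}$.

At each point, $c$ is an $n\times n$ matrix with entries in $M$. The map \eqref{eq clifford} is its image under the homomorphism $M\to\Cl(W_0)=\End S_b$ induced by $\Phi$. The inverse of \eqref{eq clifford} is a polynomial in it, so its entries lie in the image of $M$. The kernel of the homomorphism is generated by $\ker\Phi$. This subspace lies in the radical of $Q$, so it generates a nilpotent ideal. Therefore $c$ is invertible.
\end{proof}

The bundles $W_a$ with $a$ odd now form a summand on which $\theta$ vanishes. We move this summand to weight zero, so that $V$ is the odd part of $E$ and $W$ is the even part.

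\subsection{The Cayley isomorphism}

\begin{theorem}\label{thm cayley}
After passing to a finite cover, there is a holomorphic isomorphism $F\cong T$, so that $V\cong T^*\oplus T$. Under this isomorphism, $Q$ restricts for each $i$ to a nonzero endomorphism of $\Sym^2T_i$, which is parallel for the K\"ahler--Einstein metric.
\end{theorem}

\begin{proof}
The largest and the smallest Harder--Narasimhan slopes are additive under tensor products. Since $T\otimes M\cong F\otimes M$, the bundle $F$ is semistable of slope $\mu$, and then $M$ is semistable of slope $0$.

Work with coherent sheaves modulo those supported in codimension at least two. Consider the finite graded sums $\bigoplus_{k\in\Z}A_k$, where $A_k$ is torsion free and semistable of slope $k\mu$, with graded morphisms. They form a rigid abelian tensor category with $\End(\cO)=\C$, and the generic fiber is a fiber functor. The Tannakian subcategory generated by $T$ and $F$ is therefore the category of representations of a complex linear algebraic group $H$ \cite{Deligne}. We regard $T_i$, $F$ and $M$ as $H$-modules, and $Q$ and $c$ as equivariant linear maps.

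By Section \ref{sec KE}, the representations of the complexified holonomy group $K^\C$ form a full subcategory closed under subobjects. So $H$ surjects onto $K^\C$ \cite[Proposition 2.21]{DM}. Write $H=R\ltimes U$, with $R$ reductive and $U$ unipotent. Then $U$ acts trivially on $T$, and the identity component $R^0$ surjects onto $K^\C$.

The characters of $R^0$ lie in an integral domain. We can thus cancel $M$ and conclude that $F\cong T$ as $R^0$-modules. Let $F=\bigoplus F_i$ be the corresponding decomposition. The $T_i$ are $R$-modules which are irreducible and pairwise non-isomorphic under $R^0$. Hence $F_i$ is an $R$-submodule, and $F_i\cong T_i\otimes I_i$ for a character $I_i$ of the finite group $R/R^0=H/H^0$.

Fix $i$. Since $K_i$ contains the scalars, there is a central cocharacter of $R^0$ acting with a positive weight on $T_i$ and $F_i$, and trivially on the other summands. Comparing weights gives $Q(\Sym^2T_i)\subset\Sym^2F_i$. Let $M'\subset M$ be the highest weight space of this cocharacter. On highest weight spaces, $c$ restricts to an isomorphism
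\[T_i\otimes M'\to F_i\otimes M',\]
whose entries are the multiplications by elements of $T_i\otimes F_i^*$. Suppose that $Q(\Sym^2T_i)=0$. Then these elements anticommute and have square zero, so they annihilate a common nonzero vector of $M'$. This contradicts injectivity. Hence $Q(\Sym^2T_i)\neq0$.

Now $Q(\Sym^2T_i)$ is an $H$-submodule of $\Sym^2F$. Its contraction with $F^*$ is a nonzero $H$-submodule of $F$ contained in $F_i$, so it equals $F_i$. Thus $F_i$ is an irreducible $H$-module, and $U$ acts trivially on it. We conclude that $F\cong\bigoplus T_i\otimes I_i$ as $H$-modules.

The $I_i$ correspond to torsion line bundles, and an isomorphism of vector bundles outside codimension two extends to $X$. On a finite cover the $I_i$ are trivial, so $F\cong T$. Finally, $Q$ is a holomorphic endomorphism of $\Sym^2T$, and so it is parallel.
\end{proof}

From now on we identify $V_{-1}$ with $T$ and $V_1$ with $T^*$. Thus $\Phi$ is a map $\End T\to W_0$.

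\section{Uniformization}

\begin{lemma}\label{lem adjoint}
Suppose that $K_i=\U(n_i)$ with $n_i\geq2$. Then $\Phi$ embeds $\End T_i$ as a subbundle of $W_0$. The subbundle
\[A_i=T_i^*\oplus\End T_i\oplus T_i\subset V_1\oplus W_0\oplus V_{-1}\]
is invariant under $\theta(x)$ for $x\in T_i$. For some constant $\kappa\neq0$, the action on $f\in T_i^*$, $B\in\End T_i$ and $z\in T_i$ is
\begin{equation}\label{eq adjoint}
\theta(x)f=x\otimes f,\qquad\theta(x)B=-\kappa\big(Bx+\tr(B)x\big),\qquad\theta(x)z=0.
\end{equation}
\end{lemma}

\begin{proof}
The holonomy acts irreducibly on $\Sym^2T_i$, so $Q$ is a nonzero scalar there. This means that $Q(A,B)=\kappa(\tr AB+\tr A\tr B)$ on $\End T_i$. This form is nondegenerate, so $\Phi$ is injective on each fiber of $\End T_i$. The first formula in \eqref{eq adjoint} is the definition of $\Phi$. The second follows from \eqref{eq Q} and the inclusion $Q(\Sym^2T_i)\subset\Sym^2T_i$.

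For the third, take $x\neq0$ and choose $y\in T_i$ independent of $x$. The map $B\mapsto B+\tr(B)\Id$ is bijective, so there is a $B$ with $\theta(y)B=z$ and $\theta(x)B=0$. Then $\theta(x)z=\theta(y)\theta(x)B=0$.
\end{proof}

\begin{theorem}\label{thm uniformization}
If $X$ has a maximal representation, then $\wX$ is a bounded symmetric domain.
\end{theorem}

\begin{proof}
It is enough to show that each de Rham factor with $K_i=\U(m)$ and $m=n_i\geq2$ is a ball. Write the K\"ahler--Einstein form as $\sum\omega_j$ according to the splitting of $T$. The $\omega_j$ are closed. Put $\eta=\prod_{j\neq i}\omega_j^{n_j}$, and let $\pi$ be the Hermitian projection of $E$ onto $A_i$.

Wedging with $\eta$ kills all components of a form except those along $T_i$. Since $\theta(T_i)$ preserves $A_i$, the Chern--Weil formula gives
\[\int_Xc_1(A_i)\wedge\omega_i^{m-1}\wedge\eta=-C\int_X\sum_k\big(|\nabla_{\bar x_k}\pi|^2+|[\theta(x_k),\pi]|^2\big),\]
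where $C>0$ and $x_k$ is a unitary basis of $T_i$. The left side is zero because $c_1(A_i)=0$. So the integrand vanishes. As $\pi$ is self-adjoint, it commutes with the flat connection $D$ in the directions of $T_i\oplus\overline{T_i}$.

The connection $\pi D$ on $A_i$ is therefore flat along the leaves of $T_i$, and
\[\int_X\ch_2(A_i)\wedge\omega_i^{m-2}\wedge\eta=0.\]
On the other hand,
\[\ch_2(A_i)=(2m+2)\ch_2(T_i)-c_1(T_i)^2=m\,c_1(T_i)^2-2(m+1)\,c_2(T_i).\]
Represent this class by the Chern forms of the Levi-Civita connection. The leaves are K\"ahler--Einstein, so the integrand is pointwise non-positive, and it vanishes only where the holomorphic sectional curvature of the leaf is constant \cite{CO,Yau}. Thus the factor is a ball.
\end{proof}

\section{Maximal representations and higher Teichm\"uller components}

\subsection{Parallel sections}
We continue with a maximal fixed point. By Theorem \ref{thm uniformization}, after passing to a finite cover we have $X=X_1\times\dots\times X_r$. Each $X_j$ is a curve, a ball quotient of dimension at least two, or the quotient of a bounded symmetric domain of rank at least two by an irreducible lattice. Each $T_i$ is pulled back from one of the $X_j$.

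\begin{proposition}\label{prop parallel}
For each $i$, the holomorphic section $v_i=\Phi(\Id_{T_i})$ of $W_0$ is nonzero and parallel.
\end{proposition}

\begin{proof}
The function $\langle v_i,v_i\rangle$ is constant. If it is nonzero and $v_i$ spans a parallel line subbundle, then $v_i$ is parallel. We will use this twice.

The graded Higgs bundle $E$ is an orthogonal direct sum of graded stable Higgs bundles \cite[\S4]{Sim92}. The weight $1$ part of each is a sum of some of the $T_l^*$, and its weight $-1$ part is a sum of some of the $T_l$. By Theorem \ref{thm cayley} and \eqref{eq Q}, a summand which contains $T_l^*$ also contains $v_l$ and $T_l$. Let $E'$ be the summand containing $T_i^*$. By stability its weights have no gaps, so they lie between $-2$ and $2$.

The monodromy of $E'$ is an irreducible representation of $\prod\pi_1(X_j)$. So $E'=E_1\boxtimes\dots\boxtimes E_r$ for stable harmonic bundles $E_j$ on $X_j$. Restricting to slices shows that each $E_j$ is fixed by $\C^*$, and hence is graded. The grading of a stable Higgs bundle is unique up to a shift, so we may assume that $E'$ has the tensor product grading. Let $\ell_j$ be the difference between the highest and lowest weights of $E_j$. Then $\sum\ell_j\leq4$. If $\ell_j=0$ then $E_j$ is unitary. If $\ell_j>0$, its highest and lowest graded pieces have nonzero degree.

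Consider a product $P_1\boxtimes\dots\boxtimes P_r$ of graded pieces with odd total weight. It is a direct summand of $T$ or of $T^*$. Restricting to slices, we see that each $P_j$ is a sum of bundles $\cO$, $T_l$ and $T_l^*$. Each stable summand of $T$ occurs once and is nontrivial on exactly one factor. It follows that
\begin{equation}\label{eq star}
P_j\cong\cO\ \text{ for all $j$ but one, and the remaining $P_j$ has nonzero degree.}
\end{equation}

\emph{Case (1): $\ell_j,\ell_k>0$ for some $j\neq k$.} By \eqref{eq star}, a product which involves an extreme piece of $E_j$ and an extreme piece of $E_k$ has even weight. So $\ell_j$ and $\ell_k$ are even. Hence $\ell_j=\ell_k=2$ and the other factors are unitary. By \eqref{eq star} again, the other factors and the middle pieces of $E_j$ and $E_k$ are all isomorphic to $\cO$. Their product is a parallel line subbundle $L\cong\cO$ of $W_0$, and $\Phi(\End T_i)\subset L$. As $T_i$ is stable, $\Phi:\End T_i\to\cO$ is a multiple of the trace. Since $Q\neq0$ on $\End T_i$, we have $\langle v_i,v_i\rangle\neq0$. So $v_i$ is parallel.

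In the remaining cases only one $\ell_j$ is positive, and by \eqref{eq star} the bundle $E'$ is pulled back from $X_j$.

\emph{Case (2): $X_j$ is a curve.} Here $E'_1=T_i^*$ and $E'_{-1}=T_i$ are line bundles, and $\langle v_i,v_i\rangle\neq0$ by Theorem \ref{thm cayley}. Thus $\theta v_i$ vanishes nowhere, and $E'_0=\cO v_i\oplus\ker(\theta|_{E'_0})$. The kernel is a direct summand of the Higgs bundle $E'$, so it is zero. Hence $v_i$ spans the parallel line bundle $E'_0$.

\emph{Case (3): $X_j$ is a ball quotient of dimension at least two.} The bundle $A_i$ of Lemma \ref{lem adjoint} is a Higgs subbundle of $E'$ of degree zero, so $E'=A_i$. Up to rescaling the summand $T_i$, the formulas \eqref{eq adjoint} are those of the bracket in $\mathfrak{sl}(\cO\oplus T_i)$. So $E'$ is the Higgs bundle of the adjoint representation of $\pi_1(X_j)$. Its harmonic metric is the locally homogeneous one, for which $\Id_{T_i}$ is parallel.

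\emph{Case (4): $X_j$ has rank at least two.} By superrigidity \cite{Margulis,MSY,JY}, the harmonic map of $E'$ is totally geodesic. In other words $\nabla\theta=0$ on $E'$, where $T$ has the Levi-Civita connection. The curvature of $E'_{-1}$ is then parallel, so this bundle is a sum of Hermite--Einstein bundles. All of them have slope $\mu$. Hence $\nabla$ agrees with the Levi-Civita connection on $E'_{\pm1}$. Thus $\Phi|_{\End T_i}$ and $v_i$ are parallel.

It remains to show that $v_i\neq0$. After rescaling, the identification of $T_i$ with a subbundle of $V_{-1}$ is isometric, and conjugation $T_i\to T_i^*$ is metric duality. Let $x\in T_i$ be a unit highest weight vector for $K_i$, that is, a root vector of a long noncompact root $\gamma$. Put $N=\theta(x)$ and $h=[N^*,N]$, acting on $E'$.

Up to sign, $h$ is the curvature of $\nabla$ in the direction $(x,\bar x)$. So it acts on $E'_{\pm1}$ as a nonzero multiple of the coroot of $\gamma$. Thus $hx=-ax$ and $h\bar x=a\bar x$ with $a\neq0$. Since $\gamma$ is long, these eigenvalues are simple on $E'_{-1}$ and $E'_1$ respectively. From $\nabla\theta=0$ we get $[h,N]=\theta(hx)=-aN$. So $N$, $h$ and $N^*$ span a copy of $\mathfrak{sl}_2$, for which $\bar x$ has weight $2$.

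It follows that $w=N\bar x=\Phi(x\otimes\bar x)$ is nonzero, that $hw=0$, that $Nw=\beta x$ with $\beta\neq0$, and that $N^*w=|w|^2\bar x$. Therefore
\[\bar w=N^*x=\beta^{-1}N^*Nw=\beta^{-1}NN^*w=\zeta w,\qquad\zeta=\beta^{-1}|w|^2.\]
The holonomy preserves $\Phi|_{\End T_i}$ and the conjugation, and it is transitive on unit highest weight vectors. So $\zeta$ does not depend on $x$.

The highest weight vectors form a connected complex submanifold which spans the fiber of $T_i$. A Hermitian form vanishing on them is therefore zero, so the elements $x\otimes\bar x$ span the Hermitian endomorphisms over $\R$. Hence $\overline{\Phi(A)}=\zeta\,\Phi(A^*)$ for all $A\in\End T_i$. Take a unitary basis $x_k$ of $T_i$ and use the symmetry of \eqref{eq Q}:
\[\langle v_i,v_i\rangle=\sum_{k,l}\big\langle\Phi(x_l\otimes\bar x_k),\Phi(x_k\otimes\bar x_l)\big\rangle=-\zeta^{-1}\sum_{k,l}|\Phi(x_l\otimes\bar x_k)|^2\neq0.\qedhere\]
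\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm main}
Let $X$ be a K\"ahler hyperbolic manifold of dimension $n$ and let $q\geq2$. Every representation $\rho:\pi_1(X)\to\SO_0(2n,q)$ satisfies $|e(\rho)|\leq|\chi(X)|$. Equality holds if and only if $\wX$ is a bounded symmetric domain and $\rho$ is spacelike cocompact on a finite index subgroup. In that case $\rho$ is discrete and faithful.
\end{theorem}

\begin{proof}
The inequality is Theorem \ref{thm MW}. Suppose that $\rho$ is maximal, and let $\rho_0$ be a fixed point in its component. By Theorem \ref{thm uniformization}, $\wX$ is a bounded symmetric domain. Pass to a finite cover, with group $\Gamma'$, on which Proposition \ref{prop parallel} holds for $\rho_0$.

The space of parallel sections of $W_0$ is invariant under conjugation, and $\langle\,,\rangle$ is negative definite on its real points. So there is a real parallel section $v$ with $\langle v,v\rangle=-1$ and $\langle v,v_i\rangle\neq0$ for all $i$. The map $x\mapsto\theta(x)v$ is a holomorphic endomorphism of $T$, so it is a scalar on each $T_i$. Its trace on $T_i$ is $-\langle v,v_i\rangle$, because $\theta$ is skew. Hence it is invertible. Since $\nabla v=0$, we have
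\[D_{x+\bar x}v=\theta(x)v+\overline{\theta(x)v}\in V_{-1}\oplus V_1.\]
Thus $Dv$ is an isomorphism from the real tangent bundle onto $V_\R$. This means that $v$ is an equivariant spacelike immersion of $\wX$ into the quadric $\langle v,v\rangle=-1$. The induced metric is complete by cocompactness, so $\rho_0|_{\Gamma'}$ is spacelike cocompact.

By Borel density, $\Gamma'$ has no infinite nilpotent normal subgroup. Theorem \ref{thm BK} then shows that $\rho|_{\Gamma'}$ is spacelike cocompact. So $\rho$ has discrete image and finite kernel. The kernel is trivial, because $X$ is aspherical and so $\Gamma$ is torsion free.

Conversely, suppose that $X$ is aspherical and that $\rho|_{\Gamma'}$ is spacelike cocompact. The quotient of the spacelike submanifold is a closed aspherical $2n$-manifold with fundamental group $\Gamma'$, and its tangent bundle is a maximal positive subbundle of the flat bundle. It is homotopy equivalent to $\Gamma'\backslash\wX$. Hence $|e(\rho)|=|\chi(X)|$.
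\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor ball}
Let $X$ be an aspherical compact K\"ahler manifold of dimension $n\geq2$ with hyperbolic fundamental group. A representation into $\SO_0(2n,q)$ is maximal if and only if it is $\HH^{2n,q-1}$-convex cocompact. If one exists, then $X$ is a ball quotient, $q\geq n^2$, and on a finite index subgroup it can be deformed to $\Ad\oplus\alpha$, where $\alpha$ takes values in $\mathrm O(q-n^2)$.
\end{corollary}

\begin{proof}
The manifold $X$ is K\"ahler hyperbolic \cite{Gromov}. Convex cocompactness is equivalent to being projective Anosov with negative limit set \cite{DGK}, so it can be tested on a finite index subgroup. The equivalence now follows from Theorems \ref{thm BK} and \ref{thm main}, since the last paragraph of the previous proof uses only that $X$ is aspherical. A bounded symmetric domain with a hyperbolic cocompact lattice is a ball. A maximal fixed point is therefore as in Case (3) above. It is the sum of the adjoint representation, of signature $(2n,n^2)$, and a flat summand contained in $W$.
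\end{proof}

\begin{corollary}\label{cor degree}
Let $f:X\to N$ be a continuous map from a K\"ahler hyperbolic $n$-fold to a closed oriented locally symmetric $2n$-manifold of noncompact type. Then $|\deg f|\,|\chi(N)|\leq|\chi(X)|$. Equality holds if and only if $f$ is a homotopy equivalence followed by a finite covering, and then $X$ is locally symmetric.
\end{corollary}

\begin{proof}
After passing to finite covers, the adjoint representation of $\pi_1(N)$ with the Killing form, plus a trivial negative line, takes values in some $\SO_0(2n,q)$. Its positive bundle is the tangent bundle of $N$. So its pullback by $f$ has Euler number $\pm\deg(f)\chi(N)$, and the inequality follows. If equality holds, Theorem \ref{thm main} shows that $X$ is locally symmetric, hence aspherical, and that $f_*$ is injective on $\pi_1(X)$. Its image has finite index because $\deg f\neq0$. The lift of $f$ to the corresponding cover of $N$ is a homotopy equivalence. The converse is clear.
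\end{proof}

\appendix
\section{$L^2$-cohomology on the universal cover}\label{appendix}

Write $\omega=d\alpha$ on $\wX$, with $\alpha$ real and bounded. For a harmonic bundle $(S,\theta)$ put $D''=\dbar+\theta$ and $D'=D-D''$. These operators satisfy the K\"ahler identities \cite[\S\S1--2]{Sim92}. So the Laplacian $\Delta_D=2\Delta_{D''}$ commutes with $\omega\wedge$. After twisting by a Hermitian holomorphic line bundle of curvature $\Theta$, the same identities give the Akizuki--Nakano formula
\begin{equation}\label{eq AN}
\Delta_{D''}=\Delta_{D'}+[i\Theta,\Lambda].
\end{equation}
For a summand $C^\bullet$, let $A^k(C)=\bigoplus_jA^{0,k-j}(C^j)$. The elliptic operator $\cD=D''+(D'')^*$ preserves $A^\bullet(C)$, and its index on $X$ is $\chi(C^\bullet)$. All metrics below are complete, so these operators are essentially self-adjoint.

\begin{proof}[Proof of Proposition \ref{prop L2}]
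We follow \cite{Gromov,Ey94}. Let $\varphi$ be a compactly supported $S$-valued $k$-form on $\wX$ with $k<n$, and put $\varphi'=\omega^{n-k}\wedge\varphi$. Then
\[\varphi'=D(\alpha\wedge\omega^{n-k-1}\wedge\varphi)+\alpha\wedge\omega^{n-k-1}\wedge D\varphi.\]
The map $\varphi\mapsto\varphi'$ is bounded, has bounded inverse, and commutes with $\Delta_D$. Pairing with $\varphi'$ gives
\[\|\varphi\|^2\leq C_1\|\varphi\|\big(\|D^*\varphi'\|+\|D\varphi\|\big)\leq C_2\|\varphi\|\,(\Delta_D\varphi,\varphi)^{1/2}.\]
So on $\wX$ the Laplacian is bounded below by a positive constant in all degrees other than $n$. By Atiyah's $L^2$-index theorem \cite{Atiyah}, $(-1)^n\chi(C^\bullet)$ is the von Neumann dimension of the kernel of $\cD$ on $L^2A^n(C)$. In particular it is non-negative.

Suppose that $\chi(C^\bullet)=0$, so that this kernel vanishes. The nonzero spectrum of $\cD^2$ in degree $n$ is contained in its spectrum in degrees $n\pm1$. Hence $\cD$ has a bounded inverse on $L^2A^\bullet(C)$.

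Let $L_t$ be the trivial line bundle on $\wX$ with the unitary connection $d-it\alpha$. It is holomorphic, with $i\Theta=t\omega$. The twisted operator $\cD_t$ differs from $\cD$ by $t$ times a bounded operator. So there is a $t_0>0$ such that
\begin{equation}\label{eq invertible}
\cD_t\ \text{ is invertible on }\ L^2A^\bullet(C\otimes L_t)\ \text{ for }\ |t|\leq t_0.
\end{equation}
By the $L^2$-index theorem for projective actions \cite[\S2.3]{Gromov}, the polynomial
\[\int_X\sum_j(-1)^j\ch(C^j)\,e^{t\omega/2\pi}\td(X)\]
vanishes for $|t|\leq t_0$. Its coefficients of $t^n$ and $t^{n-1}$ give the statements about ranks and degrees.
\end{proof}

The next lemma adapts the covering argument of \cite{DD}.

\begin{lemma}\label{lem seshadri}
Suppose that $\theta:T\to\End S$ is injective at some point, and let $t>0$. There is a finite cover $X'\to X$ and a point of $X'$, with blow-up $\pi:Y\to X'$ and exceptional divisor $Z$, such that $\frac t{2\pi}\pi^*[\omega]-(n+1)[Z]$ is a K\"ahler class.
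\end{lemma}

\begin{proof}
Let $X^\circ\subset X$ be the Zariski open set where $\theta$ is injective, and let $\widehat X$ be the cover defined by the kernel of the monodromy of $S$. For a flat section $s$ on $\widehat X$, a direct computation gives
\[\partial\dbar|s|^2(x,\bar x)=2|\theta(x)s|^2+2|\theta(x)^*s|^2.\]
By the maximum principle, $\theta$ vanishes along every compact subvariety of $\widehat X$. So no irreducible compact subvariety of positive dimension meets the preimage of $X^\circ$.

The monodromy group is residually finite. So there are finite covers $X_k$ of $X$ into which all balls of radius $r_k$ in $\widehat X$ embed, with $r_k\to\infty$. An irreducible subvariety of $X_k$ of positive dimension which meets the preimage of $X^\circ$ is not contained in such a ball. By Lelong's inequality, applied on disjoint balls of a fixed small radius, its volume is at least a fixed multiple of $r_k$.

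Fix an ample line bundle $A$ on $X$. We use the following theorem of Ein, K\"uchle and Lazarsfeld \cite[Theorem 3.1]{EKL}. If every irreducible subvariety of dimension $d\geq1$ through a very general point has $A$-degree at least $(d\varepsilon)^d$, then the Seshadri constant of $A$ at a very general point is at least $\varepsilon$. It follows that, for any $N>0$, the class $\pi^*A-NZ$ is ample on the blow-up of a suitable point of a suitable $X_k$. Choose $\delta>0$ such that $\frac t{2\pi}[\omega]-\delta c_1(A)$ is K\"ahler, and take $N=(n+1)/\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop exact}]
By Proposition \ref{prop L2}, the bundles $C^{n-1}$ and $C^n$ have the same rank and the same degree. The determinant of the differential is thus a section of a line bundle of degree zero, and it vanishes either nowhere or everywhere. So it is enough to prove surjectivity at one point.

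Take $t=t_0$ as in \eqref{eq invertible}, and take $Y$ as in Lemma \ref{lem seshadri}. Let $\Sigma\subset\wX$ be the preimage of the chosen point, and let $\widetilde Y$ be the blow-up of $\wX$ along $\Sigma$. It is a covering of $Y$. For a suitable metric on $\cO_Y(-(n+1)Z)$, the line bundle
\[L'=\pi^*L_t\otimes\cO(-(n+1)Z)\]
on $\widetilde Y$ has $i\Theta=\omega'$, where $\omega'$ is the pullback of a K\"ahler form on $Y$. The bundles $\pi^*S^{(j)}\otimes\Omega^j_Y$ form a summand $C_Y^\bullet$ of the Dolbeault complex of the harmonic bundle $\pi^*S$. By \eqref{eq AN} for the metric $\omega'$, we have $\Delta_{D''}\geq1$ on $L^2A^{n+1}(C_Y\otimes L')$.

Fix $y\in\Sigma$. Let $s$ be a holomorphic section of $C^n\otimes L_t$ near $y$, and let $\phi$ be a cutoff function with small support which is equal to $1$ near $y$. The form $D''(\phi s)=\dbar\phi\wedge s$ is closed and has compact support disjoint from $\Sigma$. We can thus regard it as an element of $A^{n+1}(C_Y\otimes L')$. By the estimate above, it equals $D''u$ for a smooth $L^2$-form $u\in A^n(C_Y\otimes L')$ on $\widetilde Y$.

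Now view $u$ as a form on $\wX\setminus\Sigma$ with values in $S\otimes L_t$. Let $r$ be the minimum of $1$ and the distance to $\Sigma$. Up to uniform constants we have $r^2\omega'\lesssim\pi^*\omega\lesssim\omega'$, and the inclusion $L'\to\pi^*L_t$ has norm comparable to $r^{n+1}$. Since $u$ is an $n$-form,
\[|u|_{\omega,L_t}\lesssim r^{-n}\,r^{n+1}\,|u|_{\omega',L'}.\]
So $u$ is square integrable on $\wX$, and it extends continuously by zero across $\Sigma$.

The form $w=\phi s-u\in L^2A^n(C\otimes L_t)$ is continuous and is $D''$-closed outside a discrete set. Hence it is closed as a distribution. By \eqref{eq invertible}, $w=D''z$ for an $L^2$-form $z$ of degree $n-1$. Since $C^j=0$ for $j<n-1$, this $z$ is a section of $C^{n-1}\otimes L_t$. The form $\dbar z$ is a component of $w$, so it is locally bounded, and $z$ is continuous by elliptic regularity. Evaluating the other component at $y$ gives $\theta\wedge z(y)=s(y)$. As $s(y)$ was arbitrary, the differential is surjective at $y$.
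\end{proof}

\end{document}
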